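\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mydef}[theorem]{Definition}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\K{\mathcal{K}}
\def\eps{\varepsilon}

\title{The McKean--Vlasov interpretation of the parabolic-parabolic Keller--Segel model in the plane: Up to and beyond the critical sensitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\noindent
\textbf{Abstract:} Toma\v{s}evi\'c \cite{T} constructed the McKean--Vlasov process with memory associated with the planar parabolic-parabolic Keller--Segel system, under a smallness condition on the sensitivity $\chi$ and the initial concentration $c_0$. We show that this process exists globally for every initial law and every $c_0\in H^1(\R^2)$ if and only if $\chi\le2\pi$. Moreover, for each bound on $\|\nabla c_0\|_{L^2}$, global existence holds up to a value of $\chi$ strictly larger than $2\pi$, however concentrated the initial law is. In this whole range the density is at most $C/t$ for all $t>0$, with $C$ independent of the initial law. In particular, there is no infinite-time aggregation at the critical mass. For atomless initial laws, strong uniqueness holds for every $\chi$.\\
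\textbf{Key words:} Keller--Segel system; critical mass; singular McKean--Vlasov equation.\\
\textbf{Classification:} 60H30, 60H10, 35K45, 35Q92.

\section{Introduction}
We consider the parabolic-parabolic Keller--Segel system
\begin{equation}\label{KS}
\partial_t\rho=\nabla\cdot\big(\tfrac12\nabla\rho-\chi\rho\nabla c\big),\qquad
\alpha\,\partial_tc=\tfrac12\Delta c-\lambda c+\rho,\qquad t>0,\ x\in\R^2,
\end{equation}
with $\chi>0$, $\lambda\ge0$ and, unless stated otherwise, $\alpha=1$. The cell density $\rho_t$ has total mass one and $c_t$ is the concentration of the attractant. In this normalization the usual critical mass $8\pi$ corresponds to $\chi=2\pi$.

Let $g_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$. Talay and Toma\v{s}evi\'c \cite{TT} represent $\rho_t$ as the law at time $t$ of the process
\begin{equation}\label{SDE}
dX_t=dW_t+b_t(X_t)\,dt,\qquad \rho_t=\mathcal L(X_t),
\end{equation}
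where $W$ is a planar Brownian motion and $b=\chi\nabla c$ is given by
\begin{equation}\label{drift}
b_t=\chi e^{-\lambda t}g_t*\nabla c_0+\chi\int_0^te^{-\lambda(t-s)}\nabla g_{t-s}*\rho_s\,ds.
\end{equation}
The main theorem of \cite{T} solves the corresponding non-linear martingale problem (NLMP) when $\rho_0$ is a density, $c_0\in H^1$ and
\begin{equation}\label{small}
A_1\chi\|\nabla c_0\|_{2}+A_2\sqrt\chi<1,
\end{equation}
for explicit constants $A_1,A_2$. The marginals then obey the $L^r$ bounds of the heat kernel, uniformly in time and in $\rho_0$. Later, Fournier and Toma\v{s}evi\'c \cite{FT,FT2} obtained solutions from particle systems for any initial law, with $\chi$ still well below the critical value.

More is known about the PDE with integrable data. Global existence for $\chi<2\pi$ is due to Calvez and Corrias \cite{CC} and Mizoguchi \cite{M13}. The case $\chi=2\pi$ was treated in \cite{M13} under a symmetry or moment assumption, which Hosono \cite{H1} recently removed. These results are not uniform in time. Boundedness for all $\chi<2\pi$ is described as open in \cite{H2}, where it is proved for radial solutions when $\lambda>0$. Above $2\pi$, some radial solutions blow up \cite{M20a,M20b}. There are also global solutions above $2\pi$ when $\alpha$ is large \cite{BCD,BGK,CEM}.

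The purpose of this paper is to prove the full conclusion of \cite{T}, uniform bounds included, on the closed range $\chi\le2\pi$ and slightly beyond it, for arbitrary initial laws. The analogous statement is false when $\alpha=\lambda=0$, since critical solutions with finite second moment then concentrate in infinite time \cite{BCM}. The proof must therefore exploit the memory in \eqref{drift}.

The mechanism is as follows. If the critical mass has gathered near one point, the attractant there still increases at a rate proportional to $1/t$. Compared with the elliptic model, this acts as a repulsion. We show that it makes a truncated version of the length $\int\sqrt{\rho_t}\,dx$ grow at least like $t^{3/4}$. This is faster than the diffusive length $\sqrt t$, so a highly concentrated state is never reached. The functional $\int\sqrt\rho$ and its link with a sharp Gagliardo--Nirenberg inequality come from the work of Blanchet, Carlen and Carrillo \cite{BCC} on the elliptic model. We use a variant of the stability theorem of Carlen and Figalli \cite{CF} for that inequality. The main new estimate is Lemma~\ref{memory}, on the memory term.

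The paper is organized as follows. Section~\ref{sec:main} contains the statements, and Section~\ref{sec:est} the density estimates. Existence and uniqueness are proved in Sections~\ref{sec:ex} and~\ref{sec:uniq}, and the optimality of $2\pi$ in Section~\ref{sec:opt}. The stability inequality is proved in the Appendix.

We write $\|\cdot\|_r$ for the norm of $L^r(\R^2)$ and $\langle\cdot,\cdot\rangle$ for the usual pairing. The letter $C_0$ denotes absolute constants. Constants $C$ (large) and $c$ (small) may depend on the parameters fixed at that point. All of them may change from line to line.

\section{Main results}\label{sec:main}
We keep the notions of solution of \cite{T}, but allow $\rho_0$ to be any probability measure.

\begin{mydef}
A probability measure $\Q$ on $C([0,T];\R^2)$, with canonical process $(w_t)$, solves $(MP)$ on $[0,T]$ if:
\begin{enumerate}
\item[(i)] $\Q_0=\rho_0$.
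\item[(ii)] For $t>0$ the marginal $\Q_t$ has a density $\rho_t$, and
\begin{equation}\label{class}
\sup_{0<t\le T}t^{1-1/r}\|\rho_t\|_r<\infty\qquad\text{for all }1<r<\infty.
\end{equation}
\item[(iii)] For $f\in C_c^2(\R^2)$, the process $f(w_t)-\int_0^t(\frac12\Delta f+b_s\cdot\nabla f)(w_s)\,ds$ is a $\Q$-martingale, with $b$ given by \eqref{drift}.
\end{enumerate}
An integral solution of \eqref{KS} is a family of probability densities satisfying \eqref{class} and
\begin{equation}\label{mild}
\rho_t=g_t*\rho_0-\int_0^t\nabla\cdot g_{t-s}*(b_s\rho_s)\,ds,
\end{equation}
together with $c_t=e^{-\lambda t}g_t*c_0+\int_0^te^{-\lambda s}g_s*\rho_{t-s}\,ds$.
\end{mydef}

\begin{theorem}\label{th:ex}
For every $A\ge0$ there exist $\chi_A>2\pi$ and $C_A<\infty$ with the following property. Let $\lambda\ge0$ and $0<\chi\le\chi_A$. Let $\rho_0$ be any probability measure on $\R^2$, and let $c_0\in H^1(\R^2)$ satisfy $\|\nabla c_0\|_2\le A$. Then there is a law $\Q$ on $C([0,\infty);\R^2)$ which solves $(MP)$ on every $[0,T]$. Its marginals form an integral solution of \eqref{KS}, and
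\begin{equation}\label{bounds}
\|\rho_t\|_r\le\Big(\frac{C_A}{t}\Big)^{1-1/r}\quad(1\le r\le\infty),\qquad \|b_t\|_\infty\le\frac{C_A}{\sqrt t}\qquad\text{for all }t>0.
\end{equation}
\end{theorem}

The decay rate is optimal. Indeed \eqref{bounds} gives $\mathbb E|X_t-X_0|\le C\sqrt t$, so that $\liminf_{t\to\infty}t\|\rho_t\|_\infty>0$.

\begin{theorem}\label{th:uniq}
Let $\chi,T>0$, $\lambda\ge0$, $c_0\in H^1(\R^2)$, and suppose that $\rho_0$ has no atom. On $[0,T]$ there is at most one integral solution of \eqref{KS} and at most one solution of $(MP)$. If the latter exists, it is the law of a strong solution of \eqref{SDE}, which is pathwise unique among solutions satisfying \eqref{class}.
\end{theorem}

\begin{theorem}\label{th:blow}
For all $\chi>2\pi$, $\lambda\ge0$ and $T>0$ there are non-negative Schwartz data $(\rho_0,c_0)$ for which $(MP)$ has no solution on $[0,T]$.
\end{theorem}

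Theorems \ref{th:ex} and \ref{th:blow} immediately give the exact range of sensitivities.

\begin{cor}
The problem $(MP)$ is solvable for all probability measures $\rho_0$ and all $c_0\in H^1(\R^2)$ if and only if $\chi\le2\pi$. The supremum of the admissible values $\chi_A$ is larger than $2\pi$ for each $A$, and tends to $2\pi$ as $A\to\infty$.
\end{cor}

We now compare these statements with earlier ones, for $\alpha=1$. Condition \eqref{small} forces $\chi\to0$ as $\|\nabla c_0\|_2\to\infty$, whereas our range always contains $(0,2\pi]$. Compared with \cite{H1}, Theorem~\ref{th:ex} allows supercritical values of $\chi$ and measure data, including a Dirac mass, and it is uniform in time. Compared with \cite{H2}, it needs no symmetry and covers the critical mass and $\lambda=0$.

The other two theorems are complements and follow known lines. Theorem~\ref{th:uniq} removes the second smallness condition of \cite{T}. For densities, related uniqueness results for the PDE appear in \cite{CM,CEM,H1}. Theorem~\ref{th:blow} uses the energy--dissipation method of Winkler \cite{W}; see also \cite{M20a,M20b}. We include a short proof for data in our class.

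Our value of $\chi_A$ is not explicit, and we do not prove uniqueness when $\rho_0$ has atoms.

\section{Regular solutions and density estimates}\label{sec:est}
Put $u(t)=4\chi\rho_{2t}$, $v(t)=2\chi c_{2t}$ and $\kappa=2\lambda$. Then \eqref{KS} becomes
\begin{equation}\label{uv}
\partial_tu=\Delta u-\nabla\cdot(u\nabla v),\qquad\partial_tv=\Delta v-\kappa v+u,\qquad M:=\int u=4\chi.
\end{equation}
A \emph{regular solution} is the maximal solution issued from Schwartz data $u_0\ge0$ and $v_0$. By the standard local theory (see e.g.\ \cite[Section 3]{H1}), it is smooth, $u$ is non-negative with constant mass, and it can be continued as long as $\|u\|_\infty$ stays bounded. It remains in the Schwartz class, the first equation being linear with a smooth bounded drift. This section proves the following estimate.

\begin{proposition}\label{apriori}
For every $A\ge0$ there are $M_A>8\pi$ and $C_A$ such that every regular solution with $\kappa\ge0$, $M\le M_A$ and $\|\nabla v_0\|_2\le A$ is global, and
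$$\|u(t)\|_\infty\le C_AM/t,\qquad\|\nabla v(t)\|_\infty\le C_A/\sqrt t\qquad(t>0).$$
\end{proposition}

In the rest of the section $A$ is fixed and $M\le8\pi+1$.

\subsection{Preliminaries}
Let $G_t=g_{2t}$, so that $\|\nabla^jG_t\|_r\le C_jt^{-1-j/2+1/r}$. We have
\begin{equation}\label{duhamel}
v(t)=v^0(t)+\int_0^te^{-\kappa\sigma}G_\sigma*u(t-\sigma)\,d\sigma,\qquad v^0(t)=e^{-\kappa t}G_t*v_0,
\end{equation}
and
\begin{equation}\label{v0}
\|\nabla v^0\|_\infty+\|\Delta v^0\|_2+\sqrt t\|\Delta v^0\|_\infty\le \frac{C_0Ae^{-\kappa t}}{\sqrt t},\qquad\int_0^\infty t\|\Delta v^0\|_\infty^2\,dt\le C_0A^2.
\end{equation}
The last bound follows from $\sqrt t\|\Delta G_t*v_0\|_\infty\le C_0\|\Delta G_{t/2}*v_0\|_2$ and Plancherel's identity.

\begin{lemma}\label{linear}
If $|\nabla v|\le B$ on $[t-\tau,t]\times\R^2$, then $\|u(t)\|_\infty\le C_0M(\tau^{-1}+B^2)$.
\end{lemma}
\begin{proof}
Let $\tau'\le\tau$ and $N=\sup_{s\le\tau'}s\|u(t-\tau'+s)\|_\infty$. In Duhamel's formula for $u$, use the $L^1$ norm on the first half of the time integral and the $L^\infty$ norm on the second. This gives $N\le C_0M+C_0B\sqrt{\tau'}(M+N)$. Take $\tau'=\min(\tau,(2C_0B)^{-2})$.
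\end{proof}

\paragraph{Bubbles.} For $\mu>0$ and $\xi\in\R^2$ set
$$\Psi_{\mu,\xi}(x)=\frac{\sqrt8\,\mu}{\mu^2+|x-\xi|^2},\qquad U_{\mu,\xi}=\Psi_{\mu,\xi}^2.$$
Omitting the indices, $-\Delta\log U=U$ and $\int U=8\pi$. Moreover, for $k,\varrho>0$,
\begin{equation}\label{bubble}
|\nabla\sqrt\Psi|^2\le\frac U\mu,\qquad\int\min(U,k^2)\le C_0\mu k,\qquad\int_{|x-\xi|>\varrho}U\le\frac{8\pi\mu^2}{\varrho^2}.
\end{equation}

\paragraph{A truncation of $\int\sqrt u$.} Fix a smooth non-decreasing function $\gamma$ with $0\le\gamma(z)\le z^{1/4}$, $\gamma=0$ on $[0,1]$ and $\gamma(z)=z^{1/4}$ for $z\ge2$. Define $\beta$ by $\beta''=-4\gamma'^2$ and $\beta(0)=\beta'(\infty)=0$. Put $p(z)=\beta(z)-z\beta'(z)$, so that $p'=4z\gamma'^2$. The function $\beta$ is linear on $[0,1]$, while $\beta-\sqrt z$ and $p-\frac12\sqrt z$ are constant on $[2,\infty)$. Hence
\begin{equation}\label{beta}
\begin{gathered}
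C_0^{-1}\min(z,\sqrt z)\le\beta\le C_0\min(z,\sqrt z),\qquad0\le p\le\beta,\qquad zp\le\tfrac12\gamma^6+C_0z,\\
|\beta-2p|\le C_0,\qquad|2p-\sqrt z|\le C_0\min(\sqrt z,1).
\end{gathered}
\end{equation}
For $h>0$ define
$$f_h=\sqrt h\,\gamma\Big(\frac u{h^2}\Big),\quad p_h=h\,p\Big(\frac u{h^2}\Big),\quad S_h=h\int\beta\Big(\frac u{h^2}\Big),\quad\delta_h=4\|\nabla f_h\|_2^2-\frac12\int f_h^6.$$
Note that $\|p_h\|_2\le C_0$. Integrating by parts in \eqref{uv} gives
\begin{equation}\label{dS}
S_h'=4\|\nabla f_h\|_2^2+\int p_h\Delta v\ \ge\ \delta_h-C_0h+\int p_h(\Delta v+u).
\end{equation}
A small value of $S_h$ means concentration. Splitting at $u=h^2$ gives $M\le C_0hS_h+C_0(S_h\int u^{3/2})^{1/2}$. So, for $s$ smaller than an absolute constant,
\begin{equation}\label{conc}
M\ge4\pi,\ \ h\le s,\ \ S_h\le s\quad\Longrightarrow\quad\int u^{3/2}\ge\frac1{C_0s},\quad\int\min(u,1)\le C_0s.
\end{equation}
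We measure the distance from $u$ to a bubble by
$$\eps(\mu,\xi)=\|\sqrt u-\Psi_{\mu,\xi}\|_2,\qquad a_h(\mu,\xi)^2=\frac{\eps(\mu,\xi)^2}{\mu}+\big\||\nabla f_h|-|\nabla\sqrt{\Psi_{\mu,\xi}}|\big\|_2^2.$$
Observe that $\|u-U_{\mu,\xi}\|_1\le C_0\eps(\mu,\xi)$. The next lemma is proved in the Appendix.

\begin{lemma}\label{stab}
Suppose that $h\ge(M-8\pi)_+\|u\|_\infty^{1/2}$ and $f_h\not\equiv0$. Let $\mu=\sqrt2\,\pi\|\nabla f_h\|_2^{-2}$. Then $\int u^{3/2}\le C_0(\mu^{-1}+h)$, and there is $\xi$ such that
$\delta_h\ge C_0^{-1}a_h(\mu,\xi)^2-C_0h$.
\end{lemma}

\paragraph{A truncated entropy.} Let $\Phi(z)=\int_0^z\log_+$ and $\K=(1-\Delta)^{-1}$. For bounded integrable $u\ge0$ set
$$H(u)=\int\Phi(u)-\frac12\int u\,\K u.$$
Modifying the entropy at low densities to avoid moment assumptions is a device of Nagai \cite{N}; see also \cite{H1}. We use the logarithmic Hardy--Littlewood--Sobolev inequality \cite{CL}: if $f\ge0$ has mass $m$, finite entropy and finite logarithmic moment, then
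\begin{equation}\label{HLS}
\int f\log f+\frac2m\iint f(x)f(y)\log|x-y|\,dx\,dy\ge-m\Big(1+\log\frac\pi m\Big),
\end{equation}
with equality for $f=U_{\mu,\xi}$.

\begin{lemma}\label{H}
For functions of mass at most $9\pi$ the following hold.
\begin{enumerate}
\item[(i)] $|H(u)-H(\tilde u)|\le C_0\|u-\tilde u\|_{12/11}$.
\item[(ii)] If $L\ge1$ and $m_L=\int_{u>L}u$, then $H(u)\ge(1-\frac{m_L}{8\pi})\int_{u>L}u\log u-C_0L$.
\item[(iii)] $H(U_{\mu,\xi})$ has a finite limit $H_*$ as $\mu\to0$. If the $u_n$ have masses $M_n\to8\pi$, $\int\min(u_n,1)\to0$ and $(M_n-8\pi)_+\|u_n\|_\infty\to0$, then $\liminf H(u_n)\ge H_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) holds because the mass controls $\|\log_+u\|_{12}$ and $\|\K u\|_{12}$.

The kernel of $\K$ is radially decreasing and equals $-\frac1{2\pi}\log|x|+k_0(x)$, where $k_0$ is continuous with logarithmic growth. By Riesz's rearrangement inequality we may take $u$ radially decreasing. Then $f=u\mathbf 1_{u>L}$ is supported in a disc of area at most $\int\min(u,1)$, and
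$$\int u\,\K u\le\int f\,\K f+18\pi\|\K(u-f)\|_\infty.$$
Since $\K(u-f)\le L$, applying \eqref{HLS} to $f$ gives (ii).

The equality case of \eqref{HLS} and dominated convergence give $H_*=8\pi(\log8-2)-32\pi^2k_0(0)$. For the sequence $u_n$, repeat the argument for (ii) with $L=1$. The disc shrinks to a point, $m_1\to8\pi$, and $\|\K(u_n-f_n)\|_\infty\le C_0\|u_n-f_n\|_2\to0$. Thus $H(u_n)\ge(1-\frac{m_1}{8\pi})\int f_n\log f_n+H_*-o(1)$, and the first term is at least $-o(1)$.
\end{proof}

\subsection{Free energy}
Let $\theta(t)=\min(t,1/\kappa)$. The scaling $(u,v,\kappa)\mapsto(l^2u(l^2t,lx),v(l^2t,lx),l^2\kappa)$ preserves $M$, $\|\nabla v_0\|_2$ and $\theta\|u\|_\infty$. To \emph{normalize} a solution at a time $t_*$, we rescale so that $\theta(t_*)=1$ and then translate time so that $t_*$ becomes $1$. The result is defined on an interval $[-T_0,1]$, with
$$T_0\ge0,\qquad\kappa\le1,\qquad T_0=0\ \text{ unless }\kappa=1.$$
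The bounds \eqref{v0} remain true for $t>0$. A sequence of normalized solutions is \emph{admissible} if
\begin{equation}\label{adm}
(M_n-8\pi)_+\Big(1+\sup_{0<t\le1}t\|u_n(t)\|_\infty\Big)\longrightarrow0.
\end{equation}
Until the end of Section~\ref{sec:noconc} we consider such a sequence. We drop the index $n$, fix $t_0\in(0,1)$, and work on $[t_0,1]$ with $n$ large. The constants $C,c$ may depend on $A$ and $t_0$, but not on $n$.

Let $\hat v(t)=\int_0^te^{-\kappa\sigma}G_\sigma*u(t-\sigma)\,d\sigma$ be the attractant produced after time $0$. The heat kernel bounds give
\begin{equation}\label{far}
\|\hat v\|_2+\|\nabla(v-\hat v)\|_\infty+\|\Delta(v-\hat v)\|_2\le C.
\end{equation}
Put $q=\Delta\hat v+u$, $Y=\nabla(\log_+u-\hat v)$ and $w=\hat v-\K u$, so that $(1-\Delta)w=\hat v-q$. Define
$$F=\int\Phi(u)-\int u\hat v+\frac12\|\hat v\|_{H^1}^2=H(u)+\frac12\|w\|_{H^1}^2,\qquad D=1+\int u|Y|^2+\|q\|_2^2.$$
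The equations read
\begin{equation}\label{flux}
\partial_tu=\nabla\cdot\big(uY-u\nabla(v-\hat v)\big)+\Delta\min(u,1),\qquad\partial_t\hat v=q-\kappa\hat v,
\end{equation}
and the field under the divergence has $L^1$ norm at most $C\sqrt D$. Therefore
\begin{align}
F'&=-\int u|Y|^2+\int uY\cdot\nabla(v-\hat v)+\int\min(u,1)(u-q)+\int(\hat v-q)(q-\kappa\hat v)\notag\\
&\le-\tfrac12D+C.\label{dF}
\end{align}
It also follows from \eqref{flux} that, for $\varphi\in C_c^\infty(\R^2)$, $x_0\in\R^2$ and $\varrho\le1$,
\begin{equation}\label{speed}
\Big|\frac d{dt}\int u(t,x)\,\varphi\Big(\frac{x-x_0}\varrho\Big)dx\Big|\le C_\varphi\frac{\sqrt D}\varrho.
\end{equation}

\begin{lemma}\label{static}
At each time in $[t_0,1]$ there are $\mu\le1$ and $\xi$ such that
$$\int u^{3/2}\le\frac C\mu,\qquad\eps(\mu,\xi)^4\le C\mu\sqrt D,\qquad H(u)\le H(U_{\mu,\xi})+C\mu^{1/48}\sqrt D.$$
Moreover $|F|\le C$ on $[t_0,1]$, and $\int_{t_0}^1D\,dt\le C$.
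\end{lemma}
\begin{proof}
Take $h=\sqrt D\ge1$, which satisfies the assumption of Lemma~\ref{stab} by \eqref{adm}. If $f_h\equiv0$, or if the scale given by that lemma exceeds $1/h$, then $\int u^{3/2}\le Ch$. In this case the first two bounds hold with $\mu=1/h$ and any $\xi$.

Otherwise take $(\mu,\xi)$ from Lemma~\ref{stab}. The function $p_h$ vanishes on $\{u\le1\}$, and $|\nabla p_h|\le C\sqrt{u/h}\,|\nabla f_h|$. Hence
$$\delta_h-Ch\le4\|\nabla f_h\|_2^2+\int p_h(q-u)=\int\nabla p_h\cdot Y\le C\sqrt{h/\mu}.$$
Since $\mu h\le1$, Lemma~\ref{stab} gives the first two bounds. The third follows from Lemma~\ref{H}(i) and
$$\|u-U\|_{12/11}\le\|u-U\|_1^{3/4}\|u-U\|_{3/2}^{1/4}\le C(\mu h)^{3/16}\mu^{-1/6}.$$

Next, $\|w\|_{H^1}^2=\langle w,\hat v-q\rangle\le C\sqrt D$, so $F\le C\sqrt D$. Using this on $[t_0/2,1]$, we obtain from \eqref{dF} that $F'\le-cF_+^2+C$. Thus $F\le C$ on $[t_0,1]$, whatever the value of $F(t_0/2)$. Finally $F\ge H(u)\ge-C$ by Lemma~\ref{H}(ii) and \eqref{adm}, and we integrate \eqref{dF}.
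\end{proof}

In the concentrated regime, the dissipation cannot accumulate at one instant.

\begin{lemma}\label{noatom}
Suppose that $\int u^{3/2}\to\infty$ and $\int\min(u,1)\to0$ as $n\to\infty$, uniformly on $[t_0/2,1]$. Then $\int_{J_n}D\to0$ for all intervals $J_n\subset[t_0,1]$ with $|J_n|\to0$.
\end{lemma}
\begin{proof}
In Lemma~\ref{static}, $\mu\to0$ uniformly. Hence $\int_{t_0/2}^1(H(u)-H_*)_+dt\to0$. Choosing times at which $D\le C$, we also get $M\to8\pi$. If $t_*$ is the right end of $J_n$, Lemma~\ref{H}(iii) gives $H(u(t_*))\ge H_*-o(1)$.

Suppose that $\int_{J_n}D\ge4\epsilon>0$ along a subsequence. By \eqref{dF} there is $\tau_1\in(0,t_0/2]$ such that, for fixed $\tau\in(0,\tau_1)$, large $n$ and $t\in[t_*-\tau_1,t_*-\tau]$, we have $F(t)-F(t_*)\ge\epsilon$. By convexity of the squared norm,
\begin{equation}\label{jump}
\epsilon\le(H(u(t))-H_*)_++o(1)+C\sqrt{D(t)}\,\|w(t)-w(t_*)\|_2.
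\end{equation}
Let $Z(t)=\int_t^{t_*}\sqrt D\ge t_*-t$. Then
$$\|w(t)-w(t_*)\|_2\le CZ(t)\,|\log(t_*-t)|^{1/2}.$$
For the part $\hat v$ of $w$ this is clear from \eqref{flux}. For $\K u$, use Plancherel's identity, with \eqref{flux} at frequencies below $1/(t_*-t)$ and the mass bound at higher frequencies.

Divide \eqref{jump} by $(t_*-t)|\log(t_*-t)|^{1/2}$ and integrate. Hardy's inequality gives $\int\sqrt D\,Z/(t_*-t)\,dt\le2\int_{t_0/2}^1D\le C$. Letting $n\to\infty$ we find
$\epsilon\int_\tau^{\tau_1}s^{-1}|\log s|^{-1/2}ds\le C$, which is false for small $\tau$.
\end{proof}

\subsection{Modulation}
We now attach a moving bubble to a concentrated solution. This is a standard technique; see \cite{RS} for its use in the elliptic model. We work under the following hypothesis on an interval $I\subset[t_0,1]$ and positive numbers $h,s,\eta$:
\begin{equation}\label{hyp}
\begin{gathered}
M\ge4\pi,\qquad(M-8\pi)_+\|u\|_\infty^{1/2}\le h\le s\ \text{ and }\ S_h\le s\ \text{ on }I,\\
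|I|\ge s^2,\qquad\int_JD\le\eta\ \text{ for every interval $J\subset I$ with }|J|\le s^2.
\end{gathered}
\end{equation}
Since $D\ge1$, it implies $s^2\le\eta$. We write $o_\eta(1)$ for quantities tending to $0$ with $\eta$, uniformly in everything except $A$ and $t_0$.

\begin{lemma}\label{mod}
Assume \eqref{hyp} with $\eta$ small. There are $C^1$ functions $\mu,\xi$ on $I$ such that, with $a=a_h(\mu,\xi)$,
$$|\dot\mu|+|\dot\xi|\le C\sqrt D,\qquad\delta_h\ge ca^2-C_0h,\qquad\mu\le o_\eta(1)s,\qquad\int_{|x-\xi|\le s}u\ge8\pi-o_\eta(1).$$
\end{lemma}
\begin{proof}
\emph{Step 1. For each $t\in I$ there is $(\mu',\xi')$ with $\mu'\le o_\eta(1)s$ such that $\mu'^2u(t,\xi'+\mu'\cdot)\to U_{1,0}$ vaguely and uniformly as $\eta\to0$.}

For any $\varrho\le s$ we can find $t'\in I$ with
\begin{equation}\label{good}
\varrho^2D(t')\le\eta,\qquad\Big|\int_t^{t'}\sqrt D\Big|\le\varrho\sqrt\eta.
\end{equation}
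Let $(\mu',\xi')$ be given by Lemma~\ref{static} at time $t'$, and let $\eps'$ be the corresponding distance.

First take $\varrho=s$. By \eqref{conc}, $\mu'\le Cs$, hence $\eps'=o_\eta(1)$. Integrate $\Psi_{\mu',\xi'}$ over the disc $B(\xi',L\mu')$ and use $\sqrt u\le C_0h\beta(u/h^2)+h$. For every $L$ this gives
$$\sqrt8\pi\mu'\log(1+L^2)\le C_0s+\pi L^2\mu'^2h+\sqrt\pi L\mu'\eps'.$$
Thus $\mu'=o_\eta(1)s$. By \eqref{speed} and \eqref{good}, the smallest radius $\varrho_t$ of a disc carrying mass $2\pi$ at time $t$ is also $o_\eta(1)s$.

Now choose $t'$ again, with $\varrho=\varrho_t$. By \eqref{speed}, $u(t')$ gives mass at least $\pi$ to some disc of radius $2\varrho_t$, and at most $3\pi$ to every disc of radius $\varrho_t/2$. The first fact gives $\int u(t')^{3/2}\ge c/\varrho_t$, so $\mu'\le C\varrho_t$ and $\eps'=o_\eta(1)$. The second then gives $\mu'\ge c\varrho_t$. One more use of \eqref{speed} proves the claim.

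\emph{Step 2. Choice of the parameters.} The function $U_{\mu,\xi}$ and its three derivatives in $(\mu,\xi)$ are linearly independent. So there is $\Theta\in C_c^\infty(\R^2;\R^3)$ such that $(\mu,\xi)\mapsto\int U_{\mu,\xi}\Theta$ has a non-degenerate zero at $(1,0)$. Put
$$\mathcal N(t,\mu,\xi)=\int u(t,x)\,\Theta\Big(\frac{x-\xi}\mu\Big)dx.$$
Call $(\mu',\xi')$ a \emph{frame} at time $t$ if $\mu'^2u(t,\xi'+\mu'\cdot)$ lies in a fixed, sufficiently small, vaguely open neighbourhood of $U_{1,0}$. In the rescaled variables of a frame, $\mathcal N(t,\cdot)$ is $C^1$-close, on a fixed neighbourhood of $(1,0)$, to the same map built from $U_{1,0}$. It therefore has exactly one zero $(\mu,\xi)$ there. This zero is uniformly non-degenerate, and
\begin{equation}\label{frame}
|\mu-\mu'|+|\xi-\xi'|\le C\mu'|\mathcal N(t,\mu',\xi')|.
\end{equation}
Any two frames at time $t$ are close in these variables. Indeed, if their relative scale or position diverged, $u$ would contain two separated bubbles, which $M\le8\pi+1$ forbids; and a bubble determines its parameters. So the zero does not depend on the frame.

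Frames exist by Step 1 and remain frames at nearby times. The implicit function theorem and \eqref{speed} show that $(\mu,\xi)$ is $C^1$, with $|\dot\mu|+|\dot\xi|\le C\mu|\partial_t\mathcal N|\le C\sqrt D$. The last two assertions of the lemma follow from Step 1 and \eqref{frame}.

\emph{Step 3. The deficit.} By \eqref{conc}, $f_h\not\equiv0$. Let $(\mu_*,\xi_*)$ be given by Lemma~\ref{stab}, with distances $\eps_*$ and $a_*$. It suffices to prove $a\le Ca_*$.

If $\eps_*$ is below a small constant, then $(\mu_*,\xi_*)$ is a frame, and \eqref{frame} gives $|\mu-\mu_*|+|\xi-\xi_*|\le C\mu_*\eps_*$. The bound follows by scaling, since $\Psi_{\mu,\xi}$ and $\nabla\sqrt{\Psi_{\mu,\xi}}$ depend smoothly in $L^2$ on the parameters.

Otherwise $a_*^2\ge c/\mu_*$. By Step 1 and Lemma~\ref{stab}, $c/\mu\le\int u^{3/2}\le C_0(\mu_*^{-1}+h)$. As $\mu h\le\eta$, we get $\mu_*\le C\mu$. Hence $a^2\le C/\mu+C/\mu_*\le Ca_*^2$.
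\end{proof}

\subsection{The memory term}
We stay in the setting of Lemma~\ref{mod}. Let $\Psi,U$ be the bubble with parameters $(\mu(t),\xi(t))$. Put $\omega=\sqrt u-\Psi$, so that $\|\omega\|_2\le\sqrt\mu\,a$. Fix any $[t_1,t_2]\subset I$ and set
$$\bar\mu=\sup_I\mu,\qquad\mathcal A=\int_{t_1}^{t_2}a^2\,dt.$$
For a time lag $\sigma>0$ we write $R=\sqrt\sigma$. Integrals over $[t_1,t_2-\sigma]$ are zero if $\sigma>t_2-t_1$.

We first show that, over lags much larger than $\bar\mu^2$, the scale $\mu$ satisfies a better bound than the one given by $|\dot\mu|\le C\sqrt D$.

\begin{lemma}\label{incr}
If $R\ge2\bar\mu$, then $\displaystyle\int_{t_1}^{t_2-\sigma}|\mu(t+\sigma)-\mu(t)|^2dt\le CR^3(\mathcal A+\bar\mu)$.
\end{lemma}
\begin{proof}
We may assume $R\le1$. Let $\phi$ be smooth and non-decreasing, with $\phi=0$ on $[0,2]$ and $\phi=1$ on $[3,\infty)$. Put $y(u)=R^{-1}\int\phi(R^2u)$. Computing the areas of the level sets of $U$ gives
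$$y(U)=c_\phi\mu-\pi\mu^2/R,\qquad c_\phi=\sqrt8\pi\int\phi'(z)z^{-1/2}dz>\tfrac32\pi.$$
The derivative of this expression in $\mu$ is at least $\pi/2$ for $\mu\le R/2$. Also
\begin{equation}\label{yU}
|y(u)-y(U)|\le CR\|u-U\|_1\le CR^{3/2}a.
\end{equation}

Let $\zeta(z)=-16z^3\phi''(z^2)$ and $\psi(z)=\phi(z)-z\phi'(z)$. Since $h\le1/R$, we have $f_h=u^{1/4}$ on $\{R^2u\ge2\}$. As in \eqref{dS},
$$\frac d{dt}y(u)=\int\zeta(R\sqrt u)|\nabla f_h|^2-\frac1R\int\psi(R^2u)\,u+\frac1R\int\psi(R^2u)(\Delta v+u).$$
The sum of the first two terms vanishes when $(u,f_h)$ is replaced by $(U,\sqrt\Psi)$, because $(U,\log U)$ is a steady state. We estimate the cost of this replacement.

Both $\zeta(R\sqrt u)$ and $\zeta(R\Psi)$ vanish outside $\Omega=\{\min(\sqrt u,\Psi)\le2/R\}$. On $\Omega$ we have $\Psi\le\min(\Psi,2/R)+|\omega|$. By \eqref{bubble}, $\int_\Omega|\nabla\sqrt\Psi|^2\le C(a^2+R^{-1})$. Replacing $|\nabla f_h|^2$ by $|\nabla\sqrt\Psi|^2$ thus costs at most $Ca(a+R^{-1/2})$. Then replacing $\zeta(R\sqrt u)$ by $\zeta(R\Psi)$ costs at most
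$$\frac C\mu\int_\Omega\min(1,R|\omega|)\Psi^2\le\frac C\mu\int\big(\omega^2+|\omega|\min(\Psi,2/R)\big)\le Ca(a+R^{-1/2}).$$
Since $z\psi(z)$ is Lipschitz, the second term changes by at most $CR^{-1}\|u-U\|_1\le CaR^{-1/2}$. By \eqref{far} and \eqref{bubble}, the third term is bounded by
$$C\|\min(\sqrt u,1/R)\|_2\sqrt D\le C(a+R^{-1/2})\sqrt{\mu D}.$$
With $B=a^2+\bar\mu D$, we have shown that $|\frac d{dt}y(u)|\le C(B+\sqrt{B/R})$. Together with \eqref{yU}, this gives
$$|\mu(t+\sigma)-\mu(t)|^2\le CR^3\big(a(t)^2+a(t+\sigma)^2\big)+CR\int_t^{t+\sigma}B$$
when $\int_t^{t+\sigma}B\le R$. Otherwise the same inequality is trivial, as $\mu\le R$. Integrate in $t$ and use $\int D\le C$.
\end{proof}

Let $\tau=t+T_0$. Using $\partial_\sigma G_\sigma=\Delta G_\sigma$ in Duhamel's formula, we decompose
\begin{equation}\label{decomp}
\Delta v+u=\Delta v^0+\mathcal G_t*u(t)+\mathcal R,
\end{equation}
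where
$$\mathcal G_t=e^{-\kappa\tau}G_\tau+\kappa\int_0^\tau e^{-\kappa\sigma}G_\sigma\,d\sigma,\qquad\mathcal R(t)=\int_0^\tau e^{-\kappa\sigma}\Delta G_\sigma*\big(u(t-\sigma)-u(t)\big)\,d\sigma.$$
Since $\|\mathcal G_t\|_2\le C$, we deduce from \eqref{decomp} that $\|\mathcal R\|_2\le C\sqrt D$. The positive kernel $\mathcal G_t$ is the repulsion described in the Introduction. The next lemma shows that $\mathcal R$ cannot compensate for it. It uses no information on $u$ before time $t_1$ other than its sign and its mass.

\begin{lemma}\label{memory}
For every $\epsilon>0$, $\ \displaystyle\int_{t_1}^{t_2}\langle\Psi,\mathcal R\rangle\,dt\ge-\epsilon\mathcal A-C_\epsilon\bar\mu$.
\end{lemma}
\begin{proof}
\emph{Step 1. The kernel.} Fix $\sigma$. Put $\ell(\nu)=\log(2+R/\nu)$ and
$$k_\nu(x)=\Delta G_\sigma*\Psi_{\nu,0}(x)-\Delta G_\sigma*\Psi_{\nu,0}(0).$$
We have $\Psi_{\nu,0}=\sqrt8\pi\nu\int_0^\infty e^{-\nu^2/4r}G_r\,\frac{dr}r$, and $U_{\nu,0}$ is likewise a positive mixture of the $G_r$. Each $\Delta G_r$ attains its minimum at the origin. Consequently, for all $\nu,\nu'$ and $x_0$,
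\begin{equation}\label{pos}
k_\nu\ge0,\qquad\langle k_\nu,U_{\nu',x_0}\rangle\ge\langle k_\nu,U_{\nu',0}\rangle=:Q(\nu,\nu').
\end{equation}
The same representation gives
\begin{equation}\label{kb}
\|\nabla^jk_\nu\|_\infty+\nu\|\nabla^j\partial_\nu k_\nu\|_\infty\le\frac{C\nu\ell(\nu)}{(\nu+R)^{4+j}},\qquad j=0,1,2.
\end{equation}
In particular $\|k_\nu\|_\infty\le CR^{-3}$. Since $k_\nu$ is radial and vanishes at $0$, the bound for $j=0$ may be multiplied pointwise by $\min(1,|x|^2/R^2)$. We also have
\begin{equation}\label{mom}
\int U_{\nu,0}\min\Big(1,\frac{|x|^2}{R^2}\Big)\le\frac{C\nu^2\ell(\nu)}{(\nu+R)^2},\qquad\Big\|\Psi_{\nu,0}\min\Big(1,\frac{|x|^2}{R^2}\Big)\Big\|_2\le\frac{C\nu}R,
\end{equation}
and $|\partial_\nu U_{\nu,0}|\le2U_{\nu,0}/\nu$. Therefore
\begin{equation}\label{Qb}
|\partial_1Q(\nu,\nu)|\le\frac{C\nu^2\ell(\nu)^2}{(\nu+R)^6},\qquad|\partial_1\partial_2Q(\nu,\nu')|\le\frac{C\ell(\nu)}{R^4}\,\frac{\nu'\ell(\nu')}{(\nu'+R)^2}.
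\end{equation}
We shall also use that the mean of $\ell$ on an interval $[\nu_-,\nu_+]$ is at most $C\ell(\nu_+)$.

\emph{Step 2. Extraction of a time increment.} Let $k^t=k_{\mu(t)}(\cdot-\xi(t))$. By conservation of mass,
$$\langle\Psi,\Delta G_\sigma*(u(t-\sigma)-u(t))\rangle=\langle k^t,u(t-\sigma)-u(t)\rangle.$$
As $k^t\ge0$, we get a lower bound by discarding $u(t-\sigma)$ when $t-\sigma<t_1$ and extending the negative part to all $\sigma>0$. Thus $\int_{t_1}^{t_2}\langle\Psi,\mathcal R\rangle\ge\int_0^\infty e^{-\kappa\sigma}X_\sigma\,d\sigma$, where
$$X_\sigma=\int_{t_1}^{t_2-\sigma}\langle k^{t+\sigma}-k^t,u(t)\rangle\,dt-\int_{t_1\vee(t_2-\sigma)}^{t_2}\langle k^t,u(t)\rangle\,dt.$$
Write $\mu'=\mu(t+\sigma)$, $\xi'=\xi(t+\sigma)$ and $P(\mu)=\int_0^\mu\partial_1Q(\nu,\nu)\,d\nu$. By \eqref{pos},
$$\langle k^{t+\sigma}-k^t,U\rangle\ge Q(\mu',\mu)-Q(\mu,\mu)=P(\mu')-P(\mu)+\int_\mu^{\mu'}\!\!\int_\nu^\mu\partial_1\partial_2Q(\nu,\nu')\,d\nu'd\nu.$$
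The increment of $P$ telescopes after integration in $t$. With $\mu_+=\max(\mu,\mu')$, we get $-X_\sigma\le E_1+E_2+E_3$, where
\begin{align*}
E_1&=2\sigma\sup_{(0,\bar\mu]}|P|+\int_{t_1\vee(t_2-\sigma)}^{t_2}\langle k^t,u\rangle\,dt,\\
E_2&=\frac C{R^4}\int_{t_1}^{t_2-\sigma}|\mu'-\mu|^2\,\ell(\mu_+)\sup_{\nu\le\mu_+}\frac{\nu\ell(\nu)}{(\nu+R)^2}\,dt,\\
E_3&=\int_{t_1}^{t_2-\sigma}|\langle k^{t+\sigma}-k^t,u-U\rangle|\,dt.
\end{align*}
Set $V(t)=\sigma^{-1}(|\mu'-\mu|+|\xi'-\xi|)$. Lemmas \ref{static} and \ref{mod} give $\int_{t_1}^{t_2-\sigma}V^2\le C$.

\emph{Step 3. A bound for all lags.} By \eqref{kb} and \eqref{Qb}, $E_1\le C\sigma R^{-3}=C/R$. Also $E_2\le CR^{-5}\sigma^2\int V^2\le C/R$.

If $\sigma V\ge R/2$, the integrand of $E_3$ is at most $CR^{-3}\le CV^2/R$. Otherwise $\nu+R$ is comparable to $\mu+R$ for $\nu$ between $\mu$ and $\mu'$. By \eqref{kb} the integrand is then at most
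$$C\ell(\mu)(\mu+R)^{-4}\sigma V\sqrt\mu\,a\le CR^{-3/2}aV.$$
Hence
\begin{equation}\label{short}
-X_\sigma\le C\big(R^{-1}+R^{-3/2}\sqrt{\mathcal A}\big).
\end{equation}

\emph{Step 4. A bound for long lags.} Let $R\ge2\bar\mu$ and $\vartheta=(\bar\mu/R)^{1/2}$. Then $\nu\ell(\nu)^2\le C\vartheta R$ for $\nu\le\bar\mu$. From $u\le2U+2\omega^2$ and \eqref{kb}--\eqref{Qb},
$$|P(\nu)|\le C\vartheta\bar\mu^2R^{-5}\quad(\nu\le\bar\mu),\qquad\langle k^t,u\rangle\le C\vartheta R^{-3}\big(\bar\mu a^2+\bar\mu^2R^{-2}\big).$$
So $E_1\le C\vartheta\sigma^{-1}(\mathcal A+\bar\mu)$. Next, $E_2\le C\vartheta R^{-5}\int|\mu'-\mu|^2dt$, which obeys the same bound by Lemma~\ref{incr}.

For $E_3$, write $u-U=2\Psi\omega+\omega^2$. Changing first the centre and then the scale, we get from \eqref{kb} and \eqref{mom} that
$$\|(k^{t+\sigma}-k^t)\Psi\|_2\le C\big(\mu'\ell(\mu')+\mu\ell(\mu)\big)R^{-5}\sigma V\le C\vartheta V/\sigma.$$
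Also $\|k^{t+\sigma}-k^t\|_\infty\le C\vartheta R^{-3}$. The integrand of $E_3$ is therefore at most $C\vartheta\sigma^{-1}(\sqrt{\bar\mu}\,aV+a^2)$. Altogether
\begin{equation}\label{long}
-X_\sigma\le C(\bar\mu/R)^{1/2}\sigma^{-1}(\mathcal A+\bar\mu).
\end{equation}

\emph{Step 5. Conclusion.} Let $L\ge2$. Integrate \eqref{short} over $R\le L\bar\mu$ and \eqref{long} over $R\ge L\bar\mu$:
$$-\int_{t_1}^{t_2}\langle\Psi,\mathcal R\rangle\,dt\le C\big(L\bar\mu+\sqrt{L\bar\mu\mathcal A}+L^{-1/2}(\mathcal A+\bar\mu)\big).$$
Choose $L$ large and apply Young's inequality.
\end{proof}

\subsection{Absence of concentration}\label{sec:noconc}
By \eqref{beta} and \eqref{bubble}, $\|2p_h-\Psi\|_2\le C\sqrt{\bar\mu}\,(a+\sqrt h)$. Insert \eqref{decomp} in \eqref{dS}, and use $\|\mathcal R\|_2\le C\sqrt D$ together with Lemmas \ref{static}, \ref{mod} and \ref{memory}. Under \eqref{hyp} with $\eta$ small, we obtain for all $[t_1,t_2]\subset I$
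\begin{equation}\label{key}
S_h(t_2)-S_h(t_1)\ge\int_{t_1}^{t_2}\Big(ca^2+\langle p_h,\mathcal G_t*u\rangle-\|\Delta v^0\|_\infty S_h-C_0h\Big)dt-o_\eta(1)s.
\end{equation}

\begin{proposition}\label{noconc}
Let $c_1>0$. There is no admissible sequence with $M\ge4\pi$ for which, with some $h=h_n\to0$,
$$S_h(1)\le h\qquad\text{and}\qquad S_h(t)\ge c_1h\sqrt t\quad\text{for }0<t\le1.$$
\end{proposition}
\begin{proof}
Suppose that there is one, and fix $t_0$. By \eqref{conc}, $\|u(1)\|_\infty\ge ch^{-2}$. With \eqref{adm}, this gives $(M-8\pi)_+\|u\|_\infty^{1/2}\le h$ on $[t_0,1]$ for large $n$.

\emph{Step 1. $S_h\le Ch$ on $[t_0,1]$.} Fix a small $\eta$. Cut $[t_0,1]$ into at most $C/\eta$ intervals, on each of which $\int D\le\eta$. We claim that if $s\ge h$ and $S_h(t_2)\le s/2$ at the right end $t_2$ of such an interval, then $S_h<s$ on that interval.

If not, let $t_1<t_2$ be the last time at which $S_h=s$. If $t_2-t_1\le s^2$, we use $S_h'\ge-C\sqrt D$, which follows from \eqref{dS} and Lemma~\ref{stab}. It gives $s/2\le Cs\sqrt\eta$. If $t_2-t_1\ge s^2$, then \eqref{hyp} holds on $[t_1,t_2]$, and \eqref{key} gives $s/2\le(C\eta+o_\eta(1))s$. Both conclusions are false for small $\eta$. The claim follows, and we apply it backwards from $t=1$ with $s=2h,4h,\dots$

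\emph{Step 2. Growth of $S_h$.} Step 1 also holds on $[t_0/2,1]$. By \eqref{conc} and Lemma~\ref{noatom}, hypothesis \eqref{hyp} holds on $I=[t_0,1]$ with $s=Ch$ and $\eta=\eta_n\to0$. In particular $\bar\mu=o(h)$.

There is $\varrho\in(0,\sqrt{t_0}]$, depending only on $t_0$, such that
$$\mathcal G_t(x)\ge\frac1{5\pi t}\qquad\text{for }|x|\le2\varrho,\ t\in[t_0,1].$$
Indeed, if $\kappa\le\frac1{10}$, then $T_0=0$ and $\mathcal G_t\ge\frac9{10}G_t$. Otherwise $\mathcal G_t(x)\ge\frac1{30}\int_0^{t_0}G_\sigma(x)\,d\sigma$, which tends to infinity as $x\to0$.

For large $n$ the disc $B=B(\xi(t),\varrho)$ carries mass at least $15\pi/2$. By \eqref{beta} and \eqref{bubble},
$$\langle p_h,\mathcal G_t*u\rangle\ge\frac3{4t}\int_B2p_h\ge\frac3{4t}\Big(S_h-C_0\varrho^2h-\frac{C_0}h\Big(\bar\mu a^2+\frac{\bar\mu^2}{\varrho^2}\Big)\Big).$$
Since $\bar\mu=o(h)$, the term containing $a^2$ is absorbed in \eqref{key}. Put $j=S_h/h$ and use $j\ge c_1\sqrt t$. Uniformly in $t_0\le t_1\le t_2\le1$, we get
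$$j(t_2)-j(t_1)\ge\int_{t_1}^{t_2}\Gamma j\,dt-o(1),\qquad\Gamma(t)=\frac3{4t}-\|\Delta v^0(t)\|_\infty-\frac{C_0}{c_1\sqrt t}.$$
Thus $j-\int_{t_0}^\cdot\Gamma j$ is within $o(1)$ of a non-decreasing function, namely its running maximum. As $|\Gamma|\le C$, an integration by parts against $\exp(-\int_{t_0}^\cdot\Gamma)$ gives $j(1)\ge j(t_0)\exp(\int_{t_0}^1\Gamma)-o(1)$. By \eqref{v0} and the Cauchy--Schwarz inequality, the limit $n\to\infty$ yields
$$1\ge c_1\,t_0^{-1/4}\exp\Big(-C_0A\sqrt{\log(1/t_0)}-C_0/c_1\Big).$$
No constant in this inequality depends on $t_0$, and it fails for small $t_0$.
\end{proof}

\subsection{Density estimates}
\begin{proof}[Proof of Proposition \ref{apriori}]
We first show that $\theta(t)\|u(t)\|_\infty\le C$ whenever $M\le M_A$, for some $M_A>8\pi$. This implies global existence. If it is false, then for every $n$ there is a regular solution with $M\le8\pi+n^{-2}$ and a first time $t_n$ at which $\theta\|u\|_\infty=n$. Normalizing these solutions at any times not later than $t_n$ gives an admissible sequence.

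\emph{Step 1. Along a subsequence, there are $L\ge1$ and $\epsilon>0$ such that the solutions normalized at $t_n$ satisfy $\int_{u>L}u\le8\pi-\epsilon$ on $[\frac14,1]$.}

We may assume $M\ge4\pi$. The quantity
$$\Lambda(t,h)=\frac1{\theta(t)}\int\beta\Big(\frac{\theta(t)u(t)}{h^2}\Big)$$
is scale invariant and continuous in $t$, and $\Lambda(0+,h)=\beta'(0)M/h^2>1$ for small $h$. After any normalization, the value of $\theta$ at the new time $t\in(0,1]$ lies in $[t,1]$. By \eqref{beta}, $\beta(\theta z)\le C_0\sqrt\theta\beta(z)$. So $\Lambda\ge1$ at that time implies $S_h(t)\ge c_1h\sqrt t$, with an absolute constant $c_1$.

Suppose that for each $h>0$ we had $\inf_{t\le t_n}\Lambda(t,h)<1$ for all large $n$. The same would hold for some $h_n\to0$. Normalizing at the first time when $\Lambda(\cdot,h_n)=1$ would then contradict Proposition~\ref{noconc}. Hence, for a fixed $h$ and along a subsequence, $\Lambda(\cdot,h)\ge1$ up to time $t_n$. On $[\frac14,1]$ the normalized solutions satisfy
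$$\tfrac12c_1h\le S_h\le\frac{C_0}h\int_{u\le L}u+\frac{C_0}{\sqrt L}.$$
Taking $L$ large proves the claim.

\emph{Step 2. The contradiction.} By Lemma~\ref{static}, $H(u)\le F\le C$ on $[\frac14,1]$. Step 1 and Lemma~\ref{H}(ii) give $\int u\log_+u\le C$ there. Thus $\int_{u>K}u\le C/\log K$ for $K\ge2$. Also $u\le4n$ there. Splitting $u$ at height $K$ in Duhamel's formula, we find for $t\in[\frac12,1]$
$$\|\nabla v(t)\|_\infty\le CK+C\int_0^{1/4}\min\Big(\frac n{\sigma^{1/2}},\frac1{\sigma^{3/2}\log K}\Big)d\sigma\le CK+C\sqrt{\frac n{\log K}}.$$
Lemma~\ref{linear} gives $n=\|u(1)\|_\infty\le CK^2+Cn/\log K$. This is false if we take $K$ large and then $n$ large. So $\theta\|u\|_\infty\le C$, which for $\kappa=0$ reads $\|u(t)\|_\infty\le C/t$.

\emph{Step 3. Decay when $\kappa>0$.} The decay of bounded solutions is known \cite{NSU}, but we need uniform constants. By scaling take $\kappa=1$, in the original time variable. Then $\|u(t)\|_\infty\le C(1+1/t)$. Let $\hat v=v-v^0\ge0$. For $t\ge2$ the quantities $\|\hat v\|_\infty$, $\|\hat v\|_{H^1}$ and $\|\nabla v\|_\infty$ are bounded. By parabolic regularity, $u$ is uniformly H\"older continuous on $[2,\infty)\times\R^2$.

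For $\epsilon\in(0,1)$ define $F_\epsilon$ and $Y_\epsilon$ like $F$ and $Y$, with $\epsilon\Phi(u/\epsilon)$ and $\log_+(u/\epsilon)$ in place of $\Phi(u)$ and $\log_+u$. Since $q=\partial_t\hat v+\hat v\ge\partial_t\hat v$, the computation \eqref{dF} gives
$$F_\epsilon'\le-\tfrac12\int u|Y_\epsilon|^2+Ce^{-2t}+C\epsilon,\qquad F_\epsilon\ge-C,\qquad F_\epsilon(2)\le C_\epsilon.$$
The function $\psi=(\sqrt{ue^{-\hat v}}-\sqrt\epsilon)_+$ satisfies $\psi^2\le u\le C(\psi^2+\epsilon)$ and $|\nabla\psi|^2\le u|Y_\epsilon|^2$. The inequality $\|\psi\|_4^4\le C_0\|\psi\|_2^2\|\nabla\psi\|_2^2$ then gives $\|u\|_2^2\le C\int u|Y_\epsilon|^2+C\epsilon$. Therefore
\begin{equation}\label{mean}
\int_2^T\|u\|_2^2\,dt\le C_\epsilon+C\epsilon T.
\end{equation}

For $t_*\ge2$ let $N(\tau)=\sup_{s\le\tau}s\|u(t_*+s)\|_\infty$. Duhamel's formula from time $t_*+\tau/4$ gives $\|\nabla v\|_\infty\le Ce^{-\tau/4}+CN(\tau)/\tau$ on $[t_*+\tau/2,t_*+\tau]$. By Lemma~\ref{linear},
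$$\tau\|u(t_*+\tau)\|_\infty\le C_1\big(1+N(\tau)^2/\tau\big),$$
with $C_1$ independent of $t_*$. Let $\tau_0=8C_1^2$. By \eqref{mean} and the H\"older bound, we can choose $t_*\le C$ with $N(\tau_0)\le C_1$. If $N$ reached $2C_1$ for the first time at some $\tau>\tau_0$, the last inequality would give $2C_1\le\frac32C_1$. So $N\le2C_1$, and $\|u(t)\|_\infty\le C/t$ for all $t>0$.

\emph{Step 4. Conclusion.} In all cases $\|u(t)\|_4\le Ct^{-3/4}$. By \eqref{duhamel}, $\|\nabla v(t)\|_\infty\le C/\sqrt t$. Lemma~\ref{linear} then gives $\|u(t)\|_\infty\le CM/t$.
\end{proof}

\section{NLMP and Keller--Segel PDE: Existence}\label{sec:ex}
\begin{proof}[Proof of Theorem \ref{th:ex}]
Take $\chi_A=\min(7,M_{14A}/4)>2\pi$. Choose Schwartz probability densities $\rho_0^n\to\rho_0$ weakly, and Schwartz functions $c_0^n\to c_0$ in $H^1$ with $\|\nabla c_0^n\|_2\le A$. By Proposition~\ref{apriori}, the corresponding solutions $(\rho^n,c^n)$ are global, and $\rho^n$ and $b^n=\chi\nabla c^n$ satisfy \eqref{bounds}.

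On bounded time intervals $b^n$ is bounded and Lipschitz in space. The solution of $dX^n=dW+b^n_t(X^n)dt$ with $X_0^n\sim\rho_0^n$ has marginals $\rho^n_t$, by uniqueness for the linear Fokker--Planck equation. By \eqref{bounds}, its drift part is $\frac12$-H\"older in time, uniformly in $n$. The laws $\Q^n$ of $X^n$ are therefore tight. Let $\Q$ be the limit of a subsequence. Its marginals inherit the density bounds in \eqref{bounds}. Define $b$ from them by \eqref{drift}.

For $s<t$ the kernel $\nabla g_{t-s}$ is bounded and Lipschitz. Weak convergence gives $\|\nabla g_{t-s}*(\rho^n_s-\rho_s)\|_\infty\to0$, and this quantity is at most $C(t-s)^{-3/4}s^{-3/4}$. By dominated convergence, $\|b^n_t-b_t\|_\infty\to0$ for each $t>0$, and $\int_0^T\|b^n_t-b_t\|_\infty dt\to0$. In particular $b_t$ is continuous and satisfies \eqref{bounds}.

The functionals in condition (iii), written with $b^n$, thus converge uniformly on path space to the one written with $b$. The latter is bounded and continuous. So the martingale property passes to the limit, and $\Q$ solves $(MP)$.

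Finally, any solution of $(MP)$ satisfies $\|b_t\|_\infty\le C/\sqrt t$ by \eqref{class}, and is the law of a weak solution of \eqref{SDE}. It\^o's formula for $s\mapsto(g_{t-s}*f)(X_s)$, with $f\in C_c^\infty$, gives \eqref{mild}.
\end{proof}

\section{NLMP and Keller--Segel PDE: Uniqueness}\label{sec:uniq}
When $\rho_0$ has no atom, the smallness needed for a contraction argument holds automatically near $t=0$.

\begin{lemma}\label{littleo}
Suppose that $\rho_0$ has no atom. For any integral solution on $[0,T]$, the quantity
$$t^{3/4}\|\rho_t\|_4+t^{1/3}\|\rho_t\|_{3/2}+t^{1/6}\|b_t\|_3+t\|\nabla b_t\|_\infty$$
is bounded on $(0,T]$ and tends to $0$ as $t\to0$.
\end{lemma}
\begin{proof}
We prove the convergence; the same estimates give boundedness. From $\|b_t\|_\infty\le C/\sqrt t$ and \eqref{mild}, $\rho_t\to\rho_0$ weakly. As $\rho_0$ has no atom, $\sup_x\rho_t(B(x,\sqrt t))\to0$. Hence, for fixed $\epsilon\in(0,\frac12)$, we have $\|g_{\epsilon t}*\rho_{(1-\epsilon)t}\|_\infty=o(1/t)$. Restarting \eqref{mild} at time $(1-\epsilon)t$ gives
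$$\|\rho_t\|_4\le o(t^{-3/4})+C\sqrt\epsilon\,t^{-3/4}.$$
This handles the first term, and the second follows by interpolation.

By density of $C_c^\infty$ in $L^2$, we have $\|g_t*\nabla c_0\|_3=o(t^{-1/6})$ and $\|\nabla g_t*\nabla c_0\|_\infty=o(1/t)$. The remaining part of $\|b_t\|_3$ is at most $C\int_0^t(t-s)^{-5/6}\|\rho_s\|_{3/2}\,ds=o(t^{-1/6})$.

Let $[\cdot]$ be the H\"older seminorm of order $1/4$. Restarting \eqref{mild} at $t/2$ gives
$$[\rho_t]\le Ct^{-3/8}\|\rho_{t/2}\|_4+C\int_{t/2}^t(t-s)^{-7/8}\|b_s\rho_s\|_4\,ds=o(t^{-9/8}).$$
The remaining part of $\|\nabla b_t\|_\infty$ is therefore at most
$$Ct^{-5/4}\int_0^{t/2}\|\rho_s\|_4\,ds+C\int_{t/2}^t(t-s)^{-7/8}[\rho_s]\,ds=o(1/t).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:uniq}]
Let $\rho,\tilde\rho$ be two integral solutions, and put $N(t)=\sup_{s\le t}s^{1/3}\|\rho_s-\tilde\rho_s\|_{3/2}$. By \eqref{drift}, $\|b_s-\tilde b_s\|_3\le Cs^{-1/6}N(s)$. H\"older's inequality and Lemma~\ref{littleo} give $\|b_s\rho_s-\tilde b_s\tilde\rho_s\|_1\le o(1)s^{-1/2}N(s)$. By \eqref{mild},
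$$\|\rho_t-\tilde\rho_t\|_{3/2}\le C\int_0^t(t-s)^{-5/6}\|b_s\rho_s-\tilde b_s\tilde\rho_s\|_1\,ds.$$
So $N(t)\le o(1)N(t)$, and $N$ vanishes near $0$. If $N(t_1)=0$ for some $t_1>0$, the same estimates give $N(t)\le C_{t_1}(t-t_1)^{1/6}N(t)$ for $t>t_1$, with $C_{t_1}$ bounded for $t_1$ away from $0$. Hence $N(T)=0$.

All solutions of $(MP)$ thus have the same marginals and the same drift $b$. Let $X,\tilde X$ solve the SDE with this drift, with the same initial value and Brownian motion. Then $|X_s-\tilde X_s|\le C\sqrt s$. For small $t$ we have $\|\nabla b_r\|_\infty\le1/(4r)$ on $(0,t]$. As in Nagumo's criterion, Gronwall's lemma gives
$$|X_t-\tilde X_t|\le C\sqrt s\,(t/s)^{1/4}\longrightarrow0\qquad(s\to0).$$
At later times the drift is uniformly Lipschitz, so $X=\tilde X$. The Yamada--Watanabe theorem gives uniqueness in law and shows that the solution is strong.
\end{proof}

\section{Optimality of the threshold}\label{sec:opt}
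\begin{proof}[Proof of Theorem \ref{th:blow}]
We use the variables \eqref{uv}, with $M>8\pi$ and $\kappa\ge0$ fixed. Let $\varphi\in C_c^\infty$ be radial and non-negative with mass $M$. Take $u_0=\epsilon^{-2}\varphi(\cdot/\epsilon)$ and $v_0=\K u_0$. The regular solution is radial, and $\|v(t)\|_2\le C$ for $t\le1$, uniformly in $\epsilon$. Define $F,D,Y,q$ as before, now with $\hat v=v$. Then \eqref{dF} holds for $t\le1$ as long as the solution exists, and
$$F(0)=H(u_0)=2M\Big(1-\frac M{8\pi}\Big)\log\frac1\epsilon+O(1)\longrightarrow-\infty\qquad(\epsilon\to0).$$

Let $m(r)=\int_{|x|<r}u$. Since $\Delta v=q-u$, we have $x\cdot\nabla v\le-m(|x|)/2\pi+C|x|\sqrt D$. Therefore
$$Cr\sqrt D\ge\int_{|x|<r}uY\cdot x=\int_{|x|<r}x\cdot\big(\nabla(u-1)_+-u\nabla v\big)\ge-2m(r)+\frac{m(r)^2}{4\pi}-Cr\sqrt D.$$
It follows that $(m(r)-8\pi)_+\le\min(M,Cr\sqrt D)$.

Write $u=u_1+u_2$, where $u_1$ is the restriction of $u$ to a centred disc of mass $8\pi$. The kernel of $\K$ is at most $C|x|^{-1/2}$, so its mean on any circle of radius $r$ is at most $Cr^{-1/2}$. As $u_2$ is radial,
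$$\|\K u_2\|_\infty\le C\int\frac{u_2(y)}{|y|^{1/2}}\,dy\le C\int_0^\infty\frac{(m(r)-8\pi)_+}{r^{3/2}}\,dr\le CD^{1/4}.$$
By Lemma~\ref{H}(ii), $H(u_1)\ge-C$. Thus
$$F\ge H(u)\ge H(u_1)-\int u\,\K u_2\ge-CD^{1/4}.$$
With \eqref{dF}, the function $Z=-F$ satisfies $Z'\ge cZ_+^4-C$. Since $Z(0)\to\infty$, the lifespan of the regular solution tends to $0$ with $\epsilon$.

Choose $\epsilon$ so that the corresponding solution of \eqref{KS} blows up before $T$. If $(MP)$ had a solution on $[0,T]$, its marginals would coincide with this solution until the blow-up time, by Theorem~\ref{th:uniq}. Its drift is bounded away from $t=0$. By Lemma~\ref{linear} the density would remain bounded up to the blow-up time, which is a contradiction.
\end{proof}

\section{Appendix}
We prove Lemma~\ref{stab} by lifting to $\R^4$. This is the method of Carlen and Figalli \cite{CF}, based on a construction of Bakry. We give the details because we need different norms.

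The Bianchi--Egnell theorem \cite{BE} states that, if $\mathsf S$ is the sharp Sobolev constant in $\R^4$, there is $c>0$ such that for all $V\in\dot H^1(\R^4)$
$$\|\nabla V\|_{L^2}^2-\mathsf S\|V\|_{L^4}^2\ge c\inf_Z\|\nabla(V-Z)\|_{L^2}^2.$$
The infimum is over the extremal functions $Z(z)=k(\nu^2+|z-z_0|^2)^{-1}$, with $k\in\R$, $\nu>0$ and $z_0\in\R^4$.

\begin{proof}[Proof of Lemma \ref{stab}]
All constants here are absolute. Write $f=f_h$, $m=\int f^4\le M$ and $\delta(f)=4\|\nabla f\|_2^2-\frac12\int f^6$. By scaling assume first $\mu=1$, that is, $\|\nabla f\|_2^2=\sqrt2\pi$. Then $a_h(1,\xi)\le C$ for every $\xi$.

\emph{The case $m=8\pi$.} For $(x,y)\in\R^2\times\R^2$ put
$$V(x,y)=\frac{f(x)^2}{\sqrt8+f(x)^2|y|^2},\qquad V_\xi(x,y)=\frac1{1+|x-\xi|^2+|y|^2}.$$
The function $V_\xi$ is obtained from $\sqrt{\Psi_{1,\xi}}$ in the same way as $V$ from $f$. Integration in $y$ gives
\begin{equation}\label{lift}
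\int|\nabla_xV|^2dy=\frac{\sqrt2\pi}3|\nabla f|^2,\qquad\int|\nabla_yV|^2dy=\frac\pi{12}f^4,\qquad\int V^4dy=\frac{\pi}{48\sqrt2}f^6.
\end{equation}
Hence $\|\nabla V\|_{L^2}=\|\nabla V_0\|_{L^2}$, and $\|V_0\|_{L^4}^4-\|V\|_{L^4}^4$ is a fixed positive multiple of $\delta=\delta(f)$. It follows that $\delta\ge0$, and that $\|\nabla(V-Z)\|_{L^2}\le C\sqrt\delta$ for some extremal $Z$, centred at $z_0=(\xi,y_0)$.

We claim that $Z$ can be replaced by $V_\xi$. This is trivial unless $\delta$ is small. Comparing norms and using $V\ge0$, we get $k/\nu=1+O(\sqrt\delta)$, so we may take $k=\nu$. Since $V$ is even in $y$, the function $Z$ is within $C\sqrt\delta$ of its reflection. So $|y_0|\le C\nu\sqrt\delta$, and we may take $y_0=0$. Now
$$\nabla_yV=-2yV^2,\qquad\nabla_yZ=-2yZ^2/\nu.$$
By Sobolev's inequality $\|V^2-Z^2\|_{L^2}\le C\sqrt\delta$, and by scaling $\|yZ^2\|_{L^2(|y|\le\nu)}=c\nu$. Comparing the two identities in $L^2(\{|y|\le\nu\})$ gives $|\nu-1|\le C(1+\nu)\sqrt\delta$. This proves the claim.

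By \eqref{lift} and the triangle inequality in $L^2(dy)$ at each $x$,
$$\|f^2-\Psi_{1,\xi}\|_2^2+\big\||\nabla f|-|\nabla\sqrt{\Psi_{1,\xi}}|\big\|_2^2\le C\|\nabla(V-V_\xi)\|_{L^2}^2\le C\delta.$$

\emph{The general case.} The function $\tilde f(x)=f(x\sqrt{m/8\pi})$ falls under the first case, and
$$\delta(f)=\frac m{8\pi}\,\delta(\tilde f)+4\sqrt2\pi\Big(1-\frac m{8\pi}\Big).$$
In particular $\int f^6\le C$, and $\delta(f)\ge2\sqrt2\pi$ if $m\le4\pi$. If $m\ge4\pi$, undoing the dilation changes $\Psi$ and $\nabla\sqrt\Psi$ by $O(|m-8\pi|)$ in $L^2$, up to a translation. Let $e_0=(M-8\pi)_+$. Since $f^4\le u$,
$$\|\sqrt u-f^2\|_2^2\le M-m\le|m-8\pi|+e_0.$$
In both cases $\delta(f)\ge c\,a_h(1,\xi)^2-Ce_0$ for some $\xi$. Scaling back,
$$\delta_h\ge c\,a_h(\mu,\xi)^2-Ce_0/\mu,\qquad\int u^{3/2}\le\int f^6+Ch\le C(\mu^{-1}+h).$$
Finally, $4\sqrt2\pi/\mu=\delta_h+\frac12\int f^6\le\delta_h+M\|u\|_\infty^{1/2}$. By the assumption on $h$, we get $(1+Ce_0)\delta_h\ge c\,a_h(\mu,\xi)^2-Ch$. As $e_0\le1$, the lemma follows.
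\end{proof}

\end{document}
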